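\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
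\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}

\title{The global ACC theorem in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hacon, McKernan and Xu showed that in characteristic zero the coefficients of numerically trivial log canonical pairs of fixed dimension, if drawn from a DCC set, take only finitely many values. We prove this in every dimension over fields of sufficiently large characteristic. Neither resolution of singularities nor the minimal model program in positive characteristic is assumed. We also treat the horizontal coefficients of log Calabi--Yau fibrations, with no hypothesis on the geometric generic fiber. The main step uses the trace of Frobenius to construct a rational fibration with bounded generic fiber and to extend forms from it.
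\end{abstract}

\maketitle

\section{Introduction}

In \cite{HMX14} Hacon, McKernan and Xu proved the ascending chain condition for log canonical thresholds in characteristic zero, together with a global counterpart for log Calabi--Yau pairs. The global statement underlies many later boundedness theorems, and it makes sense over any algebraically closed field.

To formulate it, recall that a set of real numbers satisfies the DCC (resp.\ ACC) if it contains no infinite strictly decreasing (resp.\ increasing) sequence. A pair $(X,B)$ is log canonical if every prime divisor on every normal birational model of $X$ has nonnegative log discrepancy.

\begin{conjecture}[Global ACC]\label{conj}
Fix $n$ and a DCC set $I\subseteq(0,1]$. There is a finite set $I_0\subseteq I$ such that if $(X,B)$ is a projective log canonical pair of dimension $n$, the coefficients of $B$ lie in $I$, and $K_X+B\equiv0$, then the coefficients of $B$ lie in $I_0$.
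\end{conjecture}

In characteristic zero this is \cite[Theorem 1.5]{HMX14}. In characteristic $p$ it is known for surfaces, see \cite{Ale94} and \cite[Proposition 11.7]{Bir16}, and \cite[Theorem 1.4]{Wal23} for imperfect ground fields. Related boundedness theorems for threefolds of Fano type in large characteristic are due to J.~Liu and X.~Jiang, see \cite{Jia26}. These results rest on resolution of singularities and the minimal model program. Our first theorem has no restriction on the dimension.

\begin{theoremA}[Theorem \ref{thm.main}]
For every $n$ and every DCC set $I\subseteq(0,1]$ there are an integer $p_0$ and a finite set $I_0$ such that Conjecture \ref{conj} holds, with this $I_0$, over every algebraically closed field of characteristic $p>p_0$.
\end{theoremA}

The pairs in Theorem A do not form a bounded family, so the theorem cannot be deduced from \cite{HMX14} by spreading out.

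In practice one applies global ACC to a general fiber of a fibration. In characteristic $p$ that fiber need not be log canonical, or even reduced. The next theorem avoids this difficulty.

\begin{theoremB}[Theorem \ref{thm.main}]
For $n$ and $I$ as above there are $p_0$ and a finite set $I_0$ with the following property. Let $X\to Z$ be a projective surjective morphism of normal varieties over an algebraically closed field of characteristic $p>p_0$, with $\dim X=n$. Let $(X,B)$ be log canonical with coefficients in $I$ and $K_X+B\sim_{\R,Z}0$. Then every component of $B$ that dominates $Z$ has coefficient in $I_0$.
\end{theoremB}

We outline the proof and its sources. In Section \ref{sec.fib} we choose a big divisor $L$ close to the pseudoeffective boundary in the direction of $-B$, and we study the sections of its multiples that are very singular at a generic point. In characteristic zero, the differentiation lemma of \cite{EKL95} turns a gap between the resulting base loci into a fibration; compare \cite{HK03,AI20}. We replace differentiation by the trace of Frobenius, using devices from \cite{BMS08,CTX15,MS14}. The result is a rational fibration whose generic fiber has bounded degree, and so has a log resolution when $p\gg0$.

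In Section \ref{sec.ext} we extend log pluricanonical forms from this fiber. The iteration is modeled on those of Siu and P\u aun \cite{Siu98,Pau07}, with the trace in place of a vanishing theorem, as in \cite{Pat14}. The point that needs care is that the fibration may have base points. Together with an argument on toroidal valuations like that of \cite{HMX13}, this controls the horizontal coefficients. In Section \ref{sec.coef} we move the vertical coefficients to the base. For this we reduce modulo $p$ the b-semiampleness theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}, applied to the bounded family of fibers.

\begin{remark}
The bound $p_0$ comes from noetherian induction and is not explicit. We prove nothing for $p\le p_0$.
\end{remark}

\section{Preliminaries}

Throughout, $k$ is algebraically closed of characteristic $p>0$ and $q=p^e$. Let $F/k$ be a function field of transcendence degree $n$. A \emph{prime divisor over $F$} is a divisorial valuation $v$ with value group $\Z$. Given a field $k\subseteq\kappa\subseteq F$, we call $v$ \emph{horizontal} if it is trivial on $\kappa$. Otherwise $v$ is \emph{vertical}, and $v|_\kappa$ is a positive multiple of a prime divisor over $\kappa$.

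For $0\ne\theta\in(\Omega^n_{F/k})^{\otimes N}$ put $A_\theta(v)=1+\ord_v(\theta)/N$. If $\theta$ is a wedge product of forms $df/f$, then $A_\theta\ge0$.

\begin{definition}
Let $\cN(F)$ be the real vector space of functions on the prime divisors over $F$ spanned by $v\mapsto v(f)$ for $f\in F^\times$ and by $v\mapsto v(\alpha^*R)$. Here $\alpha$ is a rational map to an abelian variety over $k$, and $R$ is an algebraically trivial divisor whose support does not contain the image of $\alpha$. A \emph{Calabi--Yau function} is a function $A=A_\theta+Q$ with $Q\in\cN(F)$.
\end{definition}

If $X$ is normal and projective and $K_X+B\equiv0$, then the log discrepancy of $(X,B)$ is a Calabi--Yau function. Indeed, $K_X+B$ is a real combination of numerically trivial Cartier divisors, and a multiple of each is linearly equivalent to a pullback from the Albanese variety.

\begin{lemma}\label{lem.N}
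Let $Y$ be a smooth projective geometrically connected model of $F/\kappa$, let $Q\in\cN(F)$, and put $Q_Y=\sum_{E\subseteq Y}Q(E)E$. Then $Q_Y\equiv0$, and $Q(v)=v(Q_Y)$ for horizontal $v$. If $Q_Y=0$, then $Q$ is the pullback of an element of $\cN(\kappa)$.
\end{lemma}

\begin{proof}
Rational maps from $Y$ to abelian varieties are morphisms, which gives the first two claims. For the last, linear algebra over $\Q$ reduces us to $Q=\Div f+\alpha^*R$, with $\alpha$ mapping to an abelian variety $V$. The differences of geometric points of $\alpha(Y)$ generate an abelian subvariety $V'$, which is defined over $k$ by Chow's theorem \cite{Con06}. Since $\alpha^*R\sim0$ on $Y$, the restriction of $R$ to $V'$ is torsion. So a multiple of $R$ is linearly equivalent to a pullback from $V/V'$. The map $Y\to V/V'$ factors through $\Spec\kappa$. Hence a multiple of $Q$ differs from an element of $\cN(\kappa)$ by some $\Div f'$. As $f'$ has no zeros or poles on $Y$, it lies in $\kappa$.
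\end{proof}

Our induction will introduce affine parameters, so we work with open varieties. A divisor on a smooth quasi-projective variety $U$ is \emph{big} if it is $\R$-linearly equivalent to an ample divisor plus an effective one. Write $k_U$ for the fraction field of $\cO(U)$.

\begin{definition}
An \emph{$I$-datum} is a smooth quasi-projective variety $U$ together with a Calabi--Yau function $A$ on $F=k(U)$ such that
\begin{itemize}
\item[(a)] the nonzero coefficients of $B=\sum_{D\subseteq U}b_DD$, where $b_D=1-A(D)$, lie in $I$;
\item[(b)] $A(v)\ge0$ whenever $v$ is trivial on $k_U$.
\end{itemize}
A prime divisor $D\subseteq U$ is \emph{essential} if, for each divisor $M$, the divisor $M-sD$ is not big for $s\gg0$.
\end{definition}

Adding a real multiple of $K_U+B$ preserves bigness, because $K_U+B$ extends to a numerically trivial divisor on some projective compactification. An essential divisor is trivial on $k_U$, since no nonzero regular function can vanish along it.

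Fix a nonzero $\eta\in\Omega^n_{F/k}$. We write $K$ for its divisor on any normal model of $F$, over $k$ or over $\kappa$, and we regard all sections of divisors as elements of $F$. For a divisor $M$ on $U$ we write $H^0(M)=H^0(U,\cO(M))$. The $e$-th iterate of the Cartier operator, trivialized by $\eta$, is a $p^{-e}$-linear map $\Tr:F\to F$. For a reduced divisor $\Gamma$,
\begin{equation}\label{eq.trace}
\Tr\big(\cO(K+\Gamma+qM)\big)\subseteq\cO(K+\Gamma+M),
\end{equation}
with equality where the model is regular and $\Gamma$ has simple normal crossings.

We also need jets transverse to a fibration. Let $s_1,\dots,s_r$ be a separating transcendence basis of $\kappa/k$. Put $\fq=\ker(F\otimes_k\kappa\to F)$ and $\epsilon_i=1\otimes s_i-s_i\otimes1$. The $\fq$-adic completion of $F\otimes\kappa$ is $F[[\epsilon]]$. The first factor maps to the constants, and the second maps into $\kappa[[\epsilon]]$ by Taylor expansion.

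\begin{definition}
For a divisor $M$ on $U$ and $h\ge0$, let $W^h(M)$ be the set of $y\in F$ with the following property: for each $|\alpha|\le h$, some element of $H^0(M)\otimes\kappa$ has expansion $y\epsilon^\alpha+(\text{terms of degree}>|\alpha|)$.
\end{definition}

These are $\kappa$-vector spaces, and $W^h(M)W^{h'}(M')\subseteq W^{h+h'}(M+M')$. The space $W(M):=W^0(M)$ is the $\kappa$-span of $H^0(M)$.

\begin{lemma}\label{lem.W}
For $\Gamma$ reduced, $\Tr\big(W^{q(h+r)}(K+\Gamma+qM)\big)\subseteq W^h(K+\Gamma+M)$.
\end{lemma}

\begin{proof}
Tensor $\Tr$ with the trace of $\kappa$ defined by $ds_1\wedge\dots\wedge ds_r$. The resulting operator is the trace defined by $\eta\wedge d\epsilon_1\wedge\dots\wedge d\epsilon_r$. It sends $y\epsilon^\beta$ to $\Tr(y)\epsilon^\alpha$ if $\beta_i=q\alpha_i+q-1$ for all $i$, and it kills the remaining monomials. If $|\alpha|\le h$, then $|\beta|\le q(h+r)$. Apply the operator to an element with leading term $y\epsilon^\beta$ and use \eqref{eq.trace}.
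\end{proof}

\section{A fibration from the trace of Frobenius}\label{sec.fib}

The following notation is in force for the rest of the paper.

\begin{notation}
Let $(U,A)$ be an $I$-datum of dimension $n$ such that $B$ has an essential component. Subtracting a multiple of $B_{\rm red}$ from a sufficiently ample divisor, we find an integral divisor $L$ such that
\begin{equation}\label{eq.L}
L-B_{\rm red}\ \text{ is big},\qquad L-2B_{\rm red}\ \text{ is not big}.
\end{equation}
Write $M\preceq t$ if $t'L-M$ is big for all $t'>t$. Thus $K\preceq0$, $K+B\preceq0$ and $B_{\rm red}\preceq1$.

Let $m\ge10$ be the least integer for which there is a divisor $M_0\preceq m$ such that $H^0(M_0)$ contains $1$ and a separating transcendence basis $z_1,\dots,z_n$ of $F/k$. Put
\[P=K+(n+2)mL,\qquad M_1=M_0+P\preceq(n+3)m.\]
No constant below depends on $m$. The bounds implicit in ``$q\gg0$'' may depend on the datum.
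\end{notation}

The purpose of this section is to prove the following.

\begin{proposition}\label{prop.fib}
Fix $n$, $I$ and a function $h:\Z_{>0}\to\Z_{>0}$. There are constants $c_0$ and $p_0$ such that for $p>p_0$ one can find a positive integer $c\le c_0$ and a field $k\subseteq\kappa\subseteq F$ with these properties.
\begin{itemize}
\item[(a)] $F/\kappa$ is a regular extension of transcendence degree $d\ge1$.
\item[(b)] If $M\preceq tm$ with $t\ge0$, then $\dim_\kappa W(M)\le(ct+1)^d$.
\item[(c)] $W^{h(c)}(P)\ne0$.
\end{itemize}
\end{proposition}

Let $\Omega\supseteq k$ be algebraically closed of infinite transcendence degree, and put $S=F\otimes_k\Omega$. A $k$-embedding $x:F\to\Omega$ is a point of $U_\Omega$, and $S_x$ is its local ring. The elements of $F^\times$ are units of $S$. The trace extends to $S$, and $\langle u\rangle:=\Tr(uS)$ is the smallest ideal $J$ with $u\in J^{[q]}$ \cite{BMS08}. Comparing ordinary and Frobenius powers of $\fm_x$ gives
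\begin{equation}\label{eq.ord}
\ord_x(u)/q-n\le\ord_x\langle u\rangle\le\ord_x(u)/q .
\end{equation}
The same holds at a point of any smooth $\Omega$-variety of dimension at most $n$.

\begin{lemma}\label{lem.gen}
Let $q\gg0$ and $0\le b\le(2m-1)q$. There is $\xi\in F^\times$ such that
\[\xi z^\alpha H^0(bL)\subseteq H^0(K+q(n+2)mL)\qquad\text{for all }\alpha\in\{0,\dots,q-1\}^n.\]
If $u\in H^0(bL)\otimes\Omega$, then $\langle u\rangle$ is generated by elements of $H^0(P)\otimes\Omega$. Moreover, the ratios of elements of $H^0(M_1)$ generate $F$ over $k$.
\end{lemma}

\begin{proof}
Both $L$ and $L'=(nm+1)L-nM_0$ are big. So for $q\gg0$ and all $j\ge0$ the divisor $K+qL'+jL$ has a nonzero section. Take for $\xi$ such a section with $j=(2m-1)q-b$. The $z^\alpha$ form a basis of $S$ over $S^q$, so the elements $\Tr(u\xi z^\alpha)$ generate $\langle u\rangle$. They lie in $H^0(P)\otimes\Omega$.

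For the last claim, $F/k(z)$ is separable, so it suffices to separate two embeddings $x\ne y$ that agree on $k(z)$. Fix $b$ and $u\in H^0(bL)\otimes\Omega$ with $u(x)\ne0=u(y)$. Then $\Tr\big(u\xi\prod_i(z_i-z_i(x))^{q-1}\big)$ lies in $H^0(P)\otimes\Omega$, and it vanishes at $y$ but not at $x$.
\end{proof}

For $\lambda>0$, let $\fb_\lambda(x)\subseteq S$ be the ideal generated by all $f\in H^0(bL)\otimes\Omega$ with $b\ge1$ and $\ord_xf>\lambda b/m$. Taking powers and multiplying by elements of $F^\times$, we see that
\begin{equation}\label{eq.rad}
f\in H^0(P)\otimes\Omega,\quad \ord_xf>(n+2)\lambda\quad\Longrightarrow\quad f\in\sqrt{\fb_\lambda(x)}.
\end{equation}
The next lemma is our substitute for differentiation.

\begin{lemma}\label{lem.diff}
Let $\mu\ge1$ and $\lambda'=\mu((n+2)\lambda+n+1)$, and let $\fp\supseteq\fb_\lambda(x)$ be a prime. If $f\in H^0(bL)\otimes\Omega$ has $\ord_xf>\lambda'b/m$, then $\ord_\fp f\ge\mu b/m$.
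\end{lemma}

\begin{proof}
Put $a=\lceil mq/(\mu b)\rceil$. By \eqref{eq.ord}, $\ord_x\langle f^a\rangle\ge\lambda'/\mu-n>(n+2)\lambda$. For $q\gg0$, Lemma \ref{lem.gen} and \eqref{eq.rad} give $\langle f^a\rangle\subseteq\fp$. Hence $f^a\in\fp^{[q]}$ and $a\ord_\fp f\ge q$. Let $q\to\infty$.
\end{proof}

\begin{lemma}\label{lem.socle}
Let $\fp\subseteq S$ be a prime. Suppose that for some $b_0\ge1$ the elements of $H^0(b_0L)\otimes\Omega$ of order at least $\mu b_0/m$ along $\fp$ generate an ideal of $S_\fp$ with radical $\fp S_\fp$. Let $J\subsetneq S_\fp$ be an ideal containing $\fp^\ell$. Then for $q\gg0$ there is $u\in H^0(bL)\otimes\Omega$ with
\[b\le(\ell+n)mq/\mu,\qquad u\notin J^{[q]},\qquad \fp u\subseteq J^{[q]}.\]
In particular $\langle u\rangle\not\subseteq J$ and $\fp\langle u\rangle\subseteq J$.
\end{lemma}

\begin{proof}
Choose finitely many such generators $f_i$, and take a monomial in them of maximal degree $a$ outside $J^{[q]}$. Since $J^{[q]}\supseteq\fp^{(\ell+n-1)q}$, we have $ab_0\le(\ell+n-1)mq/\mu$. Each $f_i$ multiplies the monomial into $J^{[q]}$, and hence so does a power of $\fp$ independent of $q$. Now fix generators of $\fp$ in some $H^0(b_1L)\otimes\Omega$. Multiply by a monomial in these of maximal degree subject to staying outside $J^{[q]}$. This adds only a bounded amount to $ab_0$.
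\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.fib}]
Increasing $h$, we may assume that all its values exceed $30(n+1)(n+2)/\min I$. To a positive integer $\lambda$ attach
\[\ell=\binom{(n+2)\lambda+n}{n},\qquad c=(n+1)\ell,\]
an integer
\[\mu>\max\{\lambda,\ \ell+n+1,\ 4(n+2),\ (n+1)(h(c)+n+1)\},\]
and $\lambda'$ as in Lemma \ref{lem.diff}. Start from $\lambda=1$ and apply $\lambda\mapsto\lambda'$ up to $n+1$ times. The dimension of $V(\fb_\lambda(x))$ at $x$ is nondecreasing and lies in $[0,n]$. So at some step $V(\fb_\lambda(x))$ and $V(\fb_{\lambda'}(x))$ have the same dimension $d$ at $x$. We fix this step; its constants are bounded in terms of $n$, $I$ and $h$. Assume $p>\ell$.

Let $G=V(\fp)$ be a $d$-dimensional component of $V(\fb_\lambda(x))$ through $x$. It is also a component of $V(\fb_{\lambda'}(x))$. By Lemma \ref{lem.diff}, $\fp$ satisfies the hypothesis of Lemma \ref{lem.socle}.

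\emph{Step 1: $G$ is attached to its generic points.} Let $y\in G(\Omega)$ be generic over the algebraic closure of $x(F)$. By Lemma \ref{lem.diff} and $\mu>\lambda$, we have $\fb_{\lambda'}(x)\subseteq\fb_\lambda(y)$. So $V(\fb_\lambda(y))\subseteq G$ near $y$. Some automorphism $\sigma$ of $\Omega/k$ takes $x$ to $y$, and it takes $\fb_\lambda(x)$ to $\fb_\lambda(y)$. Thus $V(\fb_\lambda(y))$ has dimension $d$ at $y$, and it agrees there with the smooth germ of $G$. Applying $\sigma^{-1}$, we find that $G$ is the only component of $V(\fb_\lambda(x))$ through $x$, that $G$ is smooth at $x$, and that $\sigma(\fp)=\fp$.

\emph{Step 2: $\fp$ is defined over $x(F)$.} Let $J$ be the ideal generated by $\fp\cap(F\otimes x(F))$. Its associated primes are the conjugates of $\fp$ over $x(F)$. These are components of $V(\fb_\lambda(x))$ through $x$, so $J$ is $\fp$-primary. The length of $S_\fp/JS_\fp$ is a power of $p$.

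The elements of $H^0(P)\otimes\Omega$ of order greater than $(n+2)\lambda$ at $x$ form a subspace defined over $x(F)$. By \eqref{eq.rad} this subspace lies in $J$. Hence
\begin{equation}\label{eq.ell}
\text{the image of $H^0(P)\otimes\Omega$ in $S_\fp/JS_\fp$ has dimension at most $\ell$.}
\end{equation}
Suppose $J\ne\fp$. Since $p>\ell$, there is an ideal $J'\supseteq JS_\fp$ of colength $\ell+1$. Lemmas \ref{lem.socle} and \ref{lem.gen} give an element of $H^0(P)\otimes\Omega$ with nonzero image in the socle of $S_\fp/J'$. Adjoin it to $J'$, which lowers the colength by one, and repeat. We obtain $\ell+1$ elements that are linearly independent modulo $J'$, against \eqref{eq.ell}. So $J=\fp$.

\emph{Step 3: the field $\kappa$.} Let $\kappa$ consist of the elements of $F$ that are constant on $G$, and embed it in $\Omega$ by $x$. The smallest field of definition of $\fp$ over $k$ lies in $x(F)$ and is fixed pointwise by $\sigma$. If $x(f)$ belongs to it, then $y(f)=x(f)$, so $f\in\kappa$. Thus $\fp$ is defined over $\kappa$. It contains the maximal ideal $\fq$ of $F\otimes\kappa$, so $\fp=\fq S$. Therefore $F\otimes_\kappa\Omega=S/\fp$ is a domain, and $F/\kappa$ is regular of transcendence degree $d$.

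\emph{Step 4: proof of (b).} We claim that $\ord_x(f|_G)\le cb/m$ for all $f\in H^0(bL)\otimes\Omega$ outside $\fp$. Suppose instead that this order is $o>cb/m$. Take $u$ from Lemma \ref{lem.socle} for the ideal $\fp S_\fp$; its degree is at most $mq/2$. The map $g\mapsto\Tr(ug)$ induces a nonzero $p^{-e}$-linear map of the regular local ring $\cO_{G,x}$. That map is the trace of $\cO_{G,x}$ premultiplied by some $u'\ne0$. So the image of $\langle uf^a\rangle$ in $\cO_{G,x}$ is $\langle u'f^a\rangle$, computed on $G$.

Take $a=\lceil i(n+1)q/o\rceil$ for $i=0,\dots,\ell$. For $q\gg0$ we have $ab\le mq$, so by Lemma \ref{lem.gen} these ideals are generated by restrictions of elements of $H^0(P)\otimes\Omega$. By \eqref{eq.ord} on $G$, they have $\ell+1$ different orders. This contradicts \eqref{eq.ell} and proves the claim.

If $M\preceq tm$, it follows by taking powers that every nonzero element of $W(M)\otimes_\kappa\Omega\subseteq\cO_{G,x}$ has order at most $ct$. This gives (b).

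\emph{Step 5: proof of (c).} Since $\fp=\fq S$, the element $u\in H^0(bL)\otimes\Omega$ given by Lemma \ref{lem.socle} for $\fp S_\fp$ can be constructed over $\kappa$. Here $b\le(n+1)mq/\mu$. Its expansion is
\[u\equiv\bar u\,(\epsilon_1\cdots\epsilon_r)^{q-1}\mod(\epsilon_1^q,\dots,\epsilon_r^q),\qquad \bar u\in F^\times .\]
The Hasse derivatives of $\kappa$ with respect to the $s_i$ preserve $H^0(bL)\otimes\kappa$, and they act on expansions as Hasse derivatives in $\epsilon$. The numbers $\binom{q-1}{j}$, $0\le j<q$, are prime to $p$. Hence $\bar u\in W^{q-1}(bL)$.

For $q\gg0$ we get $\bar u^{h(c)+n+1}\in W^{q(h(c)+n)}(b'L)$ with $b'\le mq$. Multiply it by the elements $\xi z^\alpha$ of Lemma \ref{lem.gen}. One of the products has nonzero trace, and this trace lies in $W^{h(c)}(P)$ by Lemma \ref{lem.W}.

\emph{Step 6: $d\ge1$.} Suppose $d=0$, so that $\fp=\fm_x$ and $\kappa=F$. For a proper ideal $J\supseteq\fm_x^2$, take $u$ from Lemma \ref{lem.socle}; then $b\le mq/4$. Put $m'=\lfloor m/4\rfloor+1$, and let $\rho$ be a nonzero section of $K+(qm'-b)L$. The map $g\mapsto\Tr(ug)\bmod J$ is nonzero and kills $\fm_x$. So $\Tr(u\rho)\in H^0(K+m'L)\otimes\Omega$ is a nonzero element of the socle of $S_x/J$. Repeating as in Step 2, we see that $K+m'L$ separates $1$-jets at $x$. The minimality of $m$ now forces $m=10$.

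By Step 5, the sections of $P$ generically generate its bundle of $h(c)$-jets. Taking the determinant shows that $P+\frac{h(c)}{n+1}K$ is $\Q$-effective. Hence
\[\tfrac{h(c)}{n+1}B\preceq10(n+2),\]
and so $3B_{\rm red}\preceq1$. This contradicts \eqref{eq.L}.
\end{proof}

\section{Extension from the generic fiber}\label{sec.ext}

We fix $\kappa$ and $c$ as in Proposition \ref{prop.fib}, write $h=h(c)$, and assume $h\ge n$. Choose $0\ne\xi\in W^h(P)$. Part (b) with $M=0$ shows that $k_U\subseteq\kappa$, so $A(v)\ge0$ for all horizontal $v$. The letter $C$ denotes constants that depend only on $n$ and $c$. It is important that they do not depend on $h$.

Call a $\kappa$-subspace of $F$ \emph{birational} if its ratios generate $F$ over $\kappa$. Our first lemma removes vertical poles, and it is what allows the fibration to have base points.

\begin{lemma}\label{lem.vert}
Suppose that $W(M)$ is birational, $y\in W^1(M)$, and $D\subseteq U$ is a vertical prime divisor. Then $y^j\in W(jM-D)$ for some $j\ge1$.
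\end{lemma}

\begin{proof}
Assume $y\ne0$. Choose a finite-dimensional $V\subseteq H^0(M)$ whose $\kappa$-span is birational and such that $V\otimes\kappa$ contains elements exhibiting $y\in W^1(M)$. Changing $M$ in its class, we may assume $1\in V$. The differentials of elements of $V$ span $\Omega_{F/\kappa}$. An element $\sum f_j\otimes c_j$ with leading term $y\epsilon_i$ gives $\sum c_j\,df_j=-y\,ds_i$. So these differentials span $\Omega_{F/k}$, and $F$ is finite over $k(V)$.

Let $X'$ be the normalization in $F$ of the projective variety defined by $V$. Then $H^0(X',\cO(j))\subseteq H^0(jM)$. Replacing $M$ and $y$ by $jM$ and $y^j$, we may assume that $V$ embeds $X'$.

Let $\tilde y\in V\otimes\kappa$ have constant term $y$. Let $O=\kappa[V/\tilde y]$ be the ring of the normal affine variety $\{\tilde y\ne0\}\subseteq X'_\kappa$, and put $\bar O=\kappa[V/y]\subseteq F$. Expansion gives a homomorphism $O\to\bar O[[\epsilon]]$. It is surjective modulo $(\epsilon)$, and its image contains an element congruent to each $\epsilon_i$ modulo $(\epsilon)^2$. So for a closed point $z\in\Spec\bar O\subseteq\Spec O$, the map
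\[\widehat{O}_z\longrightarrow\widehat{\bar O}_z[[\epsilon]]\]
is surjective. Both rings have dimension $n$, and the first is a domain by normality. Thus the map is an isomorphism.

For $s\in\kappa$, the rational function $s\otimes1$ has expansion $s\in\bar O$. By faithful flatness it lies in $O_z$. Hence every $s\in\kappa$ is regular at the image of $z$ in $X'$. Since $D$ is vertical, this image is not in the center $Z$ of $D$. So the ideal of $Z$ generates the unit ideal of $\bar O$. In other words, some $y^j$ is a $\kappa$-combination of forms of degree $j$ in $V$ that vanish on $Z$. These forms lie in $H^0(jM-D)$.
\end{proof}

\begin{lemma}\label{lem.step}
Let $Y$ be a normal projective model of $F/\kappa$ and $G$ an ample Cartier divisor on $Y$. Let $T\subseteq H^0(Y,G)$ be birational and base point free, with $T\subseteq W^{i}(M)$ for some $i\ge n$. Let $\Gamma$ be a reduced divisor on $U$. Let $\cF\subseteq F$ be a coherent $\cO_Y$-module whose stalk at the center of each horizontal prime divisor $D\subseteq U$ lies in $\cO_U(K+\Gamma)_D$. Then for $q\gg0$,
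\[\Tr H^0(Y,\cF(qG))\subseteq W^{i-n}(K+\Gamma+M).\]
\end{lemma}

\begin{proof}
Locally $\cO_Y(G)$ is generated by an element of $W(M)$. So an element of $H^0(Y,\cF(jG))$ is a rational section of $K+\Gamma+jM$ on $U$ with only vertical poles. By Lemma \ref{lem.vert}, its product with $T^{j'}$ lies in $W(K+\Gamma+(j+j')M)$ for $j'\gg0$.

The module $\bigoplus_{j\ge0} H^0(Y,\cF(jG))$ is finitely generated over $\bigoplus_jT^j$. Hence there is $j_1$ such that for $q\ge j_1$,
\[H^0(Y,\cF(qG))=H^0(Y,\cF(j_1G))\,T^{q-j_1}\subseteq W^{i(q-j_1)}(K+\Gamma+qM).\]
Since $r\le n-1$, we have $i(q-j_1)\ge q(i-n+r)$ for $q\gg0$. Apply Lemma \ref{lem.W}.
\end{proof}

We next bound the generic fiber. The space $T_1=W(M_1)$ is birational by Lemma \ref{lem.gen}. By Proposition \ref{prop.fib}, it defines a geometrically integral model $Y_0$ of $F/\kappa$ of degree at most $C$, in a projective space of dimension at most $C$. Let $Y_1$ be its normalization. On any normal model over $Y_1$, let $H$ be the divisor such that $T_1$ generates $\cO(H)$, and put $\deg Z=Z\cdot H^{d-1}$.

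Suppose that $T\subseteq W(M)$ generates $\cO(Z)$ in codimension one, where $M\preceq tm$ and $t\ge1$. Then
\begin{equation}\label{eq.deg}
\deg Z\le Ct .
\end{equation}
Indeed, we may pass to a model on which $T$ is base point free. For $j=\lceil t\rceil$, Proposition \ref{prop.fib}(b) applied to the powers of $TT_1^j$ gives
\[dj^{d-1}\deg Z\le(Z+jH)^d\le d!\,\big(c(t+(n+3)j)\big)^d.\]

\begin{lemma}\label{lem.sigma}
Let $\Sigma_1$ be the sum of the prime divisors of $Y_1$ that either are components of $B$ or are not divisors of $U$. Then $\deg\Sigma_1\le C$.
\end{lemma}

\begin{proof}
Let $\Gamma=B_{\rm red}$, and let $\cF\subseteq\cO_{Y_1}(K+\Sigma_1)$ be the largest subsheaf satisfying the condition of Lemma \ref{lem.step}. Only finitely many horizontal divisors of $U$ are exceptional over $Y_1$, so the two sheaves agree in codimension one. Take
\[T=\xi T_1^{d+1},\qquad G=(d+1)H-\Div\xi,\qquad M=P+(d+1)M_1.\]
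For $q\gg0$ the Frobenius pushforward of $\cF(qG)$ is $0$-regular with respect to $H$, by Serre vanishing, and so it is globally generated. By \eqref{eq.trace}, $\Tr H^0(\cF(qG))$ therefore generates $\cO(K+\Sigma_1+G)$ in codimension one. Lemma \ref{lem.step} and \eqref{eq.deg} give $\deg(K+\Sigma_1+G)\le C$. The same regularity argument, applied to $\cO(K)$, shows that $K+G$ has a nonzero section. So $\deg(K+G)\ge0$.
\end{proof}

Thus the image of $\Sigma_1$ lies in a hypersurface section of $Y_0$ of bounded degree. Such pairs are parametrized by a scheme of finite type over $\Z$. Take a log resolution over each generic point of characteristic zero, spread it out, and continue by noetherian induction. Then pass to the finite \'etale covers that record how the geometric components of the boundary are grouped. This gives the following.

\begin{notation}\label{not.family}
There are a scheme $\cT$ of finite type over $\Z$, a smooth projective family $\cY\to\cT$ with a fiberwise birational morphism to a family of projective varieties, and a relative simple normal crossing divisor $\sum\cE_i$. \emph{They depend only on $n$ and $c$.} For $p\gg0$, the fiber over some $\kappa$-point of $\cT$ is a resolution $Y\to Y_0$ with prime divisors $E_i$. The divisor $\Sigma=\sum E_i$ contains the exceptional divisors and the strict transform of $\Sigma_1$.

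We will refine $\cT$ by finite stratifications, and we discard the strata that do not dominate $\Spec\Z$ by increasing $p_0$.
\end{notation}

Put $a_i=A(E_i)\ge0$. All other prime divisors of $Y$ have $A=1$. By Lemma \ref{lem.N},
\begin{equation}\label{eq.a}
K+\Sigma\equiv\sum a_iE_i,\qquad A(v)=A_{Y,\Sigma}(v)+\sum a_i\,v(E_i)\quad(v\text{ horizontal}).
\end{equation}
Here the log discrepancy $A_{Y,\Sigma}(v)$ is a nonnegative integer. Let $\cD$ be the finite set of horizontal prime divisors $D\subseteq U$ with $A_{Y,\Sigma}(D)=0$. By \eqref{eq.a}, it contains every horizontal component of $B$.

For a rational number $\gamma\ge0$, call an effective $\R$-divisor $Z\equiv K+\Sigma+\gamma H$ on $Y$ \emph{$\gamma$-admissible} if $\ord_D(Z)\ge1-b_D$ for all $D\in\cD$. For example, $\sum a_iE_i$ is $0$-admissible. We now show that admissible divisors can hardly move.

\begin{proposition}\label{prop.ext}
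If $Z_0$ and $Z_1$ are $\gamma$-admissible, then
\[\deg(Z_0-Z_1)_+\le C(\gamma+1/h).\]
\end{proposition}

\begin{proof}
Blowing up strata, we obtain a log smooth pair $(Y',\Sigma')$ and a morphism $\pi:Y'\to Y$ with $K+\Sigma'=\pi^*(K+\Sigma)$, such that each $D\in\cD$ is a component of $\Sigma'$. Choose rational numbers $b'_D\in[b_D,b_D+1/h]\cap[0,1]$, with $b'_D=0$ if $b_D=0$. Put
\[\Theta=\Sigma'-\sum_{D\in\cD}(1-b'_D)D,\qquad Z'_l=\pi^*Z_l-\sum_{D\in\cD}(1-b'_D)D\quad(l=0,1).\]
Then $0\le Z'_l\equiv K+\Theta+\gamma H$. This class is rational, so after an arbitrarily small change of coefficients we may assume that the $Z'_l$ are $\Q$-divisors. On $U$, the divisor $B'=\sum_{\cD}b'_DD$ satisfies $K+B'\preceq1/h$.

Choose a multiple $N$ of $h$ such that $N\Theta$, $N\gamma$ and $NZ'_l$ are integral. The divisors $\Theta_i=\lfloor(i+1)\Theta\rfloor-\lfloor i\Theta\rfloor$ are reduced. For a divisor $G$ on $Y'$ put
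\[G_i=G+N\gamma H+iK+\lfloor i\Theta\rfloor\qquad(0\le i\le N).\]
By Fujita vanishing \cite{Kee03}, there is a divisor $G^\circ$ such that for every $G\equiv G^\circ$:
\begin{itemize}
\item $G$ and all $G_i$ are very ample;
\item $H^0(Y',G)\,T_1^{N\gamma}=H^0(Y',G_0)$;
\item $\Tr H^0(Y',K+\Theta_i+qG_i)=H^0(Y',G_{i+1})$ for all $q$ and all $i<N$.
\end{itemize}
For the second property use the Koszul complex of $T_1$. For the third, apply vanishing to the kernel of the one-step trace on $\cO(K+\Theta_i)$, twisted by the divisors $p^jG_i$.

Suppose that $G\equiv G^\circ$ and $H^0(Y',G)\subseteq W(M)$. Replace $G$ by $G-(Nn/h)\Div\xi$. Multiplying by $\xi^{Nn/h}T_1^{N\gamma}$ gives
\[H^0(Y',G_0)\subseteq W^{Nn}\big(M+(Nn/h)P+N\gamma M_1\big).\]
Let $\Gamma_i$ be the sum of the components of $\Theta_i$ that are divisors of $U$. Then $\cF=\cO(K+\Theta_i)$ and $\Gamma_i$ satisfy the condition of Lemma \ref{lem.step}. Indeed, a logarithmic form has at most a simple pole along a horizontal $D\subseteq U$, and it has none unless $A_{Y',\Theta_i}(D)=0$. In that case $D\in\cD$, so $D$ lies on $Y'$ and is a component of $\Theta_i$.

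Apply Lemma \ref{lem.step} with $T=H^0(Y',G_i)$ for $i=0,\dots,N-1$. Since $\sum\Gamma_i=NB'$, we obtain $H^0(Y',G_N)\subseteq W(M+M_2)$, where
\[M_2=(Nn/h)P+N\gamma M_1+N(K+B')\preceq CN(\gamma+1/h)m .\]
Now $G_N-NZ'_l\equiv G^\circ$, and its sections are among those of $G_N$. So the process can be repeated.

Start with any $M$ such that $H^0(Y',G^\circ)\subseteq W(M)$, and put
\[R=N(K+\Theta+\gamma H)-(Nn/h)\Div\xi.\]
After $j$ rounds,
\[H^0(Y',G^\circ+jR-jNZ'_l)\subseteq W(M+jM_2)\qquad(l=0,1).\]
Both divisors on the left are very ample. The sum of the two spaces generates their maximum in codimension one, and this maximum has degree at least $jN\deg(Z'_0-Z'_1)_+$. Apply \eqref{eq.deg}, divide by $jN$, and let $j\to\infty$.
\end{proof}

\section{Horizontal and vertical coefficients}\label{sec.coef}

We first use Proposition \ref{prop.ext} to confine the vector $a=(a_i)$ to a finite set. On a connected stratum of $\cT$, the set
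\[\Pi=\Big\{a\ge0:\ K+\Sigma\equiv\sum a_iE_i\Big\}\]
is a compact rational polytope, independent of the fiber. By the negativity lemma, $\|a-a'\|=\deg\big(\sum(a_i-a'_i)E_i\big)_+$ defines a norm on the directions of $\Pi$. The set $I^-=\{1-b:b\in I\cup\{0\}\}$ satisfies the ACC.

\begin{lemma}\label{lem.comb}
There are a finite set $\Pi_0\subseteq\Pi$ and $\delta>0$ with the following property. For each $a\in\Pi\setminus\Pi_0$ there is $a'\in\Pi$ with $\|a-a'\|\ge\delta$, such that $\nu\cdot a'\ge\nu\cdot a$ for every nonnegative integer vector $\nu$ with $\nu\cdot a\in I^-$.
\end{lemma}

\begin{proof}
Fix $a^*\in\Pi$. We claim that for $a$ near $a^*$, the condition $\nu\cdot a\in I^-$ implies $\nu\cdot a\ge\nu\cdot a^*$. If not, take counterexamples $(a^{(j)},\nu^{(j)})$ with $a^{(j)}\to a^*$. The coordinates $\nu^{(j)}_i$ with $a_i^*>0$ are bounded, so we may assume they are constant. Then $\nu^{(j)}\cdot a^*$ is a constant, and $\nu^{(j)}\cdot a^{(j)}\in I^-$ converges to it strictly from below. This violates the ACC.

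For $a\ne a^*$ near $a^*$, take $a'=a+\delta^*(a-a^*)/\|a-a^*\|$. This lies in $\Pi$ if $\delta^*$ and the neighborhood are small in terms of $a^*$. Finitely many such neighborhoods cover $\Pi$. Let $\Pi_0$ be the set of their centers.
\end{proof}

For $a\in\Pi$ put $\Xi_a=\sum(a_i-1)_+\cE_i$. Call $a$ \emph{rigid} on an integral stratum if $\Xi_a=N_\sigma(\Xi_a)$ on the generic fiber, which has characteristic zero. Here $N_\sigma$ is the negative part of the divisorial Zariski decomposition. Rigidity depends only on the support of $\Xi_a$ \cite[III.1]{Nak04}.

\begin{proposition}\label{prop.hor}
There are a finite stratification of $\cT$ and a value of $h$, depending only on $n$, $c$ and $I$, such that for $p\gg0$ the vector $a$ of \eqref{eq.a} lies in $\Pi_0$ and is rigid on the stratum of $Y$. In particular, the horizontal coefficients of $B$ lie in a finite set depending only on $n$, $c$ and $I$.
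\end{proposition}

\begin{proof}
For $D\in\cD$ put $\nu_D=(\ord_DE_i)_i$. Then $\nu_D\cdot a=1-b_D\in I^-$. If $a\notin\Pi_0$, Lemma \ref{lem.comb} gives a second $0$-admissible divisor $\sum a'_iE_i$. By Proposition \ref{prop.ext}, $\delta\le C/h$, which is false for large $h$. So $a\in\Pi_0$. For a fixed $a$, only finitely many numbers $\nu\cdot a$ lie in $[0,1]$, which gives the last assertion.

Suppose that $a\in\Pi_0$ is not rigid on some stratum. On the generic fiber, $\Xi_a-N_\sigma(\Xi_a)$ is effective, nonzero and movable. So it is not exceptional over $Y_0$, and its degree $\rho$ is positive. Fix a rational $\gamma>0$ with $C\gamma<\rho/4$. As $H$ is nef and big, $\Xi_a+\gamma H$ is big and its negative part is at most $N_\sigma(\Xi_a)$. Hence there is an effective $Z'\equiv\Xi_a+\gamma H$ with $\deg(\Xi_a-Z')_+>\rho/2$.

Spread $Z'$ and a member $H'\in|H|$ over a dense open subset of the stratum. If $Y$ lies over this subset and has vector $a$, consider
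\[Z_0=\sum a_iE_i+\gamma H',\qquad Z_1=\sum\min(a_i,1)E_i+Z'.\]
Both are $\gamma$-admissible, because $\nu_D\cdot a\le1$ forces $\ord_DE_i=0$ whenever $a_i>1$. So $\rho/2\le C(\gamma+1/h)$, which is false for large $h$. We conclude by noetherian induction on the complement of the open subset.
\end{proof}

For the vertical coefficients we need a canonical bundle formula that is valid at every $\kappa$-point of $\cT$, separable or not. We use three results in characteristic zero.
\begin{itemize}
\item[(i)] A projective $\Q$-factorial dlt $\Q$-pair of numerical log Kodaira dimension zero has a minimal model, and on it the log canonical divisor is torsion \cite{Gon11}.
\item[(ii)] A family with a given boundary has a semistable model after an alteration of the base \cite{AK00,ALT18}. That is, both spaces are smooth with simple normal crossing boundaries, and the morphism is toroidal and flat with reduced fibers.
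\item[(iii)] The moduli b-divisor of an lc-trivial fibration commutes with generically finite base change. It descends to any smooth projective base such that the family is log smooth outside a simple normal crossing divisor \cite{Amb04,Kol07,FG14}. It is b-semiample if the boundary is effective on the generic fiber \cite[Theorem 1.5]{BFMT25}.
\end{itemize}
For a finite set $\mathbf g$ of functions, write $w(\mathbf g)=\min_{g\in\mathbf g}w(g)$.

\begin{proposition}\label{prop.cbf}
Let $a$ be rigid on an integral stratum. Over a dense open subset $\cT^\circ$ of the stratum there exist:
\begin{itemize}
\item a convex combination $a=\sum_jr_ja^{(j)}$ with $r_j>0$ and $a^{(j)}\in\Pi$ rational;
\item an integer $N>0$ and relative $N$-canonical forms $\tau_j$ with divisors $N\sum_i(a^{(j)}_i-1)\cE_i$;
\item nonempty finite sets $\mathbf g_j$ of invertible functions on $\cT^\circ$.
\end{itemize}
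They have the following property. Let $\kappa/k$ be a function field, let $Y$ be the fiber over a $\kappa$-point of $\cT^\circ$, and let $\sigma\ne0$ be a top form of $\kappa/k$. If $v$ is a prime divisor over $\kappa(Y)$ with $v|_\kappa=ew$, then
\[\alpha_j(v):=A_{\tau_j\sigma^N}(v)-e\big(A_\sigma(w)-w(\mathbf g_j)/N\big)\in\tfrac1N\Z_{\ge0}.\]
For every prime divisor $w$ over $\kappa$, there is such a $v$ with all $\alpha_j(v)=0$.
\end{proposition}

\begin{proof}
We begin in characteristic zero. Let $a'$ be a rational point near $a$ in the smallest rational affine space containing $a$. Then $a'$ is rigid. On the generic fiber put $\Delta=\sum(1-a'_i)_+E_i$, so that $K+\Delta\equiv\Xi_{a'}$. By (i), $K+\Delta-\Xi_{a'}\sim_\Q0$, and the geometric generic fiber with the sub-boundary $\Delta-\Xi_{a'}$ is crepant birational to a pair with effective boundary.

So for divisible $N$ there is a relative form $\tau$ with the required divisor, and (iii) applies. The coefficient of the moduli b-divisor at $w$ is $\min_vA_{\tau\sigma^N}(v)/e-A_\sigma(w)$. By b-semiampleness, this equals $-w(\mathbf g)/N$ for a finite set $\mathbf g$ of rational functions, once $N$ is divisible enough.

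By (ii), choose an alteration $\cT'$ of a projective model of the stratum and a semistable model $f:\cY'\to\cT'$, independent of $a'$. We require that its generic fiber dominate that of $\cY$, and that its boundary contain the preimages of the $\cE_i$ and the exceptional divisors. Let $\omega$ be the line bundle of relative logarithmic top forms. By (iii), $\mathbf g$ generates an invertible sheaf on $\cT'$. Let $NZ(a')$ be the divisor of $g\tau$ as a rational section of $\omega^N$, where $g$ is a local generator of that sheaf. Then
\begin{equation}\label{eq.alpha}
A_{\tau\sigma^N}(v)-e\big(A_\sigma(w)-w(\mathbf g)/N\big)=\beta(v)+v(Z(a')).
\end{equation}
Here $\beta(v)=A_{\omega_0\wedge\sigma_0}(v)$, where $\omega_0$ generates $\omega$ at the center of $v$ and $A_{\sigma_0}(w)=0$.

Both $\omega_0$ and $\sigma_0$ are regular combinations of products of logarithmic differentials, so $\beta(v)\in\Z_{\ge0}$. The special fiber of $\cY'\times_{\cT'}\Spec\cO_w$ is generically smooth, and none of its components lies in the horizontal boundary. So its components are prime divisors with $\beta=0$.

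For each $w$ the minimum of \eqref{eq.alpha} over $v$ is zero. It follows that the vertical part of $Z(a')$ is effective. Its horizontal part is effective because $a'\ge0$. Taking $w$ centered at a given closed point of $\cT'$, we also see that $Z(a')$ contains no fiber of $f$.

The forms $\tau^{1/N}$ can be chosen so that their divisors depend affinely on $a'$. The divisor $Z(a')$ arises from these by subtracting, over each prime divisor of $\cT'$, the least coefficient. So $Z(a')$ is a rational piecewise affine function of $a'$, and hence it is affine near $a$. Choose the $a^{(j)}$ to be the vertices of a small rational simplex around $a$. Then $\sum_jZ(a^{(j)})$ is a multiple of the value of $Z$ at the barycenter, so it contains no fiber.

Now spread $f$ and these divisors out over an open subset of $\Spec\Z$, keeping all the stated properties. Choose $\cT^\circ$ so that over it $\cT'$ is finite \'etale, of degree less than every positive residue characteristic, and $\cY'$ is fiberwise birational to $\cY$.

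A $\kappa$-point of $\cT^\circ$ lifts to $\cT'$ after an extension of degree less than $p$. Such an extension is tame, so it multiplies the $\alpha_j(v)$ by the ramification index. We may therefore assume that the point lifts. By properness it extends to a map $\Spec\cO_w\to\cT'$. Formula \eqref{eq.alpha} and the assertions about $\beta$ hold for any such map, so $\alpha_j(v)\ge0$. A component of the special fiber not contained in $\sum_jZ(a^{(j)})$ has all $\alpha_j=0$. Finally, $N\alpha_j(v)$ is an integer by definition.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm.main}
Fix $n$ and a DCC set $I\subseteq(0,1]$. There are $p_0$ and a finite set $I_0$ such that, for every $I$-datum of dimension at most $n$ in characteristic $p>p_0$, each essential component of $B$ has coefficient in $I_0$. In particular, Theorems A and B hold.
\end{theorem}

\begin{proof}
We use induction on the transcendence degree of $F/k_U$, for all $n$ and $I$ at once. If it is zero, there are no essential divisors.

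Suppose that $B$ has an essential component. For each $c$, Proposition \ref{prop.hor} determines a value $h(c)\ge n$ in terms of $n$, $c$ and $I$. Apply Proposition \ref{prop.fib} with this function. Then $c\le c_0$, so only finitely many families occur in Notation \ref{not.family}. Proposition \ref{prop.hor} handles the horizontal components of $B$. In its noetherian induction we may also shrink each stratum as in Proposition \ref{prop.cbf}. So we may assume that the latter applies to $(Y,a)$, with $N$, the $r_j$ and the $\mathbf g_j$ taken from a finite list.

The function $Q=A-\sum r_jA_{\tau_j\sigma^N}$ lies in $\cN(F)$ and has $Q_Y=0$. By Lemma \ref{lem.N}, it comes from $\cN(\kappa)$. Put
\[A_\kappa(w)=A_\sigma(w)+Q(w)-\sum_j r_j\,w(\mathbf g_j)/N .\]
For $v|_\kappa=ew$ we then have
\begin{equation}\label{eq.cbf}
A(v)=eA_\kappa(w)+\alpha,\qquad\alpha\in\Lambda:=\sum_j\tfrac{r_j}{N}\Z_{\ge0},
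\end{equation}
and $\alpha=0$ for some $v$ over any given $w$. Hence $A_\kappa(w)\ge0$ if $w$ is trivial on $k_U$. Note that $\Lambda\cap[0,1]$ is finite.

The prime divisors over $\kappa$ induced by the vertical prime divisors of $U$ agree, up to a finite set, with the prime divisors of any projective model of $\kappa$. So they are exactly the prime divisors of some smooth quasi-projective model $V$ of $\kappa$, and $\cO(U)\subseteq\cO(V)$. If $D\subseteq U$ is essential and vertical, then its image $w$ is essential on $V$, as one sees by pulling back sections.

All but finitely many prime divisors of $V$ have $A_\kappa=1$. After inverting an element of $\cO(U)$ on $V$, we may assume that the remaining ones are trivial on $k_U$. Essential divisors survive this and stay essential. By \eqref{eq.cbf}, the nonzero numbers $1-A_\kappa(w)$ with $w\subseteq V$ lie in the DCC set
\[I'=\Big(\Big\{1-\frac{t-\alpha}{e}:\ t\in I^-,\ \alpha\in\Lambda,\ e\in\Z_{>0}\Big\}\cup\Big\{\frac{r_j}{N}\Big\}_j\Big)\cap(0,1].\]

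A general member of the linear system $\mathbf g_j$ may be badly singular, so we use the generic member, as in \cite{Tan24}. Take independent variables $y_{j,g}$ for $g\in\mathbf g_j$, and let $U'$ be the product of $V$ with the corresponding affine space. Put
\[t_j=\sum_{g\in\mathbf g_j}y_{j,g}\,g,\qquad A'(v)=A_{\sigma\wedge dy}(v)+Q(v)-\sum_j\frac{r_j}{N}\,v(t_j).\]
We claim that $(U',A')$ is an $I'$-datum. The pullback of $w\subseteq V$ has $A'=A_\kappa(w)$. The component of $\{t_j=0\}$ dominating $V$ has $A'=1-r_j/N$. All other prime divisors of $U'$ have $A'=1$. This gives condition (a).

For (b), let $v$ be trivial on $k_{U'}$, and write $v|_\kappa=ew$. Changing $\sigma$ and $Q$, we may assume $A_\sigma(w)=0$. (If $v$ is trivial on $\kappa$, read $e=0$.) Let $t'_j=t_j/g_j$, where $g_j\in\mathbf g_j$ has least value. Then $v(t'_j)\ge0$. In the form $\sigma\wedge dy$ we may replace $dy_{j,g_j}$ by $dt'_j=t'_j\cdot dt'_j/t'_j$. This shows that $A_{\sigma\wedge dy}(v)\ge\sum_jv(t'_j)$. Therefore
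\[A'(v)=A_{\sigma\wedge dy}(v)-\sum_j\frac{r_j}{N}\,v(t'_j)+eA_\kappa(w)\ge0,\]
which proves the claim.

The dimension of $U'$ is bounded in terms of $n$ and $I$. Since $k_{U'}\supseteq k_U(y)$ and $d\ge1$, the transcendence degree of $k(U')/k_{U'}$ is less than that of $F/k_U$. The pullback of an essential divisor of $V$ is essential on $U'$, as one sees by taking coefficients of monomials in $y$. By induction, $A_\kappa(w)$ lies in a fixed finite set whenever $w$ is induced by an essential vertical component $D$ of $B$. Then $1-b_D=eA_\kappa(w)+\alpha\le1$ lies in a fixed finite set as well. This completes the induction.

For Theorem A, take $U$ to be the smooth locus of $X$ and $A$ the log discrepancy of $(X,B)$. Every prime divisor is essential. For Theorem B, first shrink $Z$ so that it is affine, $B$ is horizontal and $K_X+B\sim_\R0$, and then make the same choice. The components of $B$ are essential because they have positive degree on the projective generic fiber.
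\end{proof}

\begin{remark}
The size of $p$ enters in Step 2 of Proposition \ref{prop.fib}, and whenever a construction on the bounded family $\cY\to\cT$ is spread out from characteristic zero.
\end{remark}

In characteristic zero, the ACC for log canonical thresholds is deduced from global ACC by adjunction to a log canonical place on a dlt modification. Theorem B supplies the global input in large characteristic, which suggests the following.

\begin{question}
Do the log canonical thresholds of $n$-dimensional pairs with DCC coefficients satisfy the ACC in large characteristic, without assuming that log resolutions exist?
\end{question}

\begin{thebibliography}{BFMT25}

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

\bibitem[ALT18]{ALT18} K.~Adiprasito, G.~Liu and M.~Temkin, \emph{Semistable reduction in characteristic 0}, arXiv:1810.03131.

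\bibitem[Ale94]{Ale94} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994).

\bibitem[Amb04]{Amb04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004).

\bibitem[AI20]{AI20} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).

\bibitem[BFMT25]{BFMT25} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Bir16]{Bir16} C.~Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[BMS08]{BMS08} M.~Blickle, M.~Musta\c t\u a and K.~E. Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008).

\bibitem[CTX15]{CTX15} P.~Cascini, H.~Tanaka and C.~Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

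\bibitem[Con06]{Con06} B.~Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. \textbf{52} (2006).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[FG14]{FG14} O.~Fujino and Y.~Gongyo, \emph{On the moduli b-divisors of lc-trivial fibrations}, Ann. Inst. Fourier \textbf{64} (2014).

\bibitem[Gon11]{Gon11} Y.~Gongyo, \emph{On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[HMX13]{HMX13} C.~D. Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013).

\bibitem[HMX14]{HMX14} C.~D. Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014).

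\bibitem[HK03]{HK03} J.-M. Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[Jia26]{Jia26} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[Kee03]{Kee03} D.~S. Keeler, \emph{Ample filters of invertible sheaves}, J. Algebra \textbf{259} (2003).

\bibitem[Kol07]{Kol07} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007.

\bibitem[MS14]{MS14} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem[Nak04]{Nak04} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[Pat14]{Pat14} Zs.~Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

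\bibitem[P\u au07]{Pau07} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

\bibitem[Siu98]{Siu98} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibitem[Tan24]{Tan24} H.~Tanaka, \emph{Bertini theorems admitting base changes}, J. Algebra \textbf{644} (2024).

\bibitem[Wal23]{Wal23} J.~Waldron, \emph{Mori fibre spaces for 3-folds over imperfect fields}, arXiv:2303.00615.

\end{thebibliography}
\end{document}
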